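# Column-Sparse Packing and Split Intervals: The Approximation Threshold k/2

Claude

*Autonomous unpublished manuscript*

## Abstract

In a $k$-column-sparse packing integer program, each binary variable appears in at most $k$ constraints. The best known approximation ratio is $2k+o(k)$. For independent set in $k$-interval graphs, the ratio $2k$ has stood since 2002.

We prove that, with unit weights, the optimal ratio for both problems is $(\frac12+o(1))k$ unless $\mathrm{NP}\subseteq\mathrm{BPP}$. Both the upper and the lower bound are new. The same threshold holds for hypergraph demand matching and for independent set in $k$-perfectly orientable and inductively $k$-independent graphs. For arbitrary weights we obtain the ratio $(1+o(1))k$. The algorithms build on the star swaps and star configuration LP of Taziki and Zenklusen.

## 1. Introduction

We study five generalizations of $k$-set packing. Each asks for a feasible set of items of maximum total weight.

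1. **$k$-column-sparse packing ($k$-CS-PIP).** Maximize $w^{\top}x$ subject to $Ax\le\mathbf 1$ and $x\in\{0,1\}^n$. The entries of $A$ lie in $[0,1]$, and each column has at most $k$ nonzero entries.
2. **$k$-hypergraph demand matching.** Each item has one demand, which it places on at most $k$ capacitated resources. This is a special case of Problem 1.
3. **Independent set in $k$-interval graphs**, or scheduling split intervals. Each item is a given union of at most $k$ closed intervals of the line. The chosen items must be disjoint.
4. **Independent set in $k$-perfectly orientable graphs.** The graph comes with an orientation in which every out-neighborhood has independence number at most $k$.
5. **Independent set in inductively $k$-independent graphs.** This is Problem 4 with an acyclic orientation.

The best previous ratios for large $k$ are as follows. We know of no better ratios for unit weights.

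| Problem | Previous ratio |
|---|---|
| $k$-CS-PIP | $2k+o(k)$ [BSSX], after $O(k^2)$ [PC] and $ek+o(k)$ [BKNS] |
| Demand matching | $2k$ [Par] |
| $k$-interval graphs | $2k$ [BHNSS] |
| $k$-perfectly orientable graphs | $2k$ [KT] |
| Inductively $k$-independent graphs | $k$ [AADK, YB] |

The strengthened LP used for $k$-CS-PIP in [BKNS, BSSX] has integrality gap at least $2k-1$ [BKNS]. The best known hardness for all five problems is $(\frac14-o(1))k$. It is inherited from $k$-set packing, where this bound was recently shown to be tight [HM, HMWZC].

### Results

**Theorem 1 (unit weights).** For every $\varepsilon>0$ and all sufficiently large $k$, each of the five problems with unit weights has a randomized $(\frac12+\varepsilon)k$-approximation.

**Theorem 2 (hardness).** For every $\varepsilon>0$ and every sufficiently large fixed $k$, none of the five problems has a randomized polynomial-time $(\frac12-\varepsilon)k$-approximation unless $\mathrm{NP}\subseteq\mathrm{BPP}$. This holds with unit weights.

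**Theorem 3 (arbitrary weights).** For every $\varepsilon>0$ and all sufficiently large $k$, each of the five problems has a randomized $(1+\varepsilon)k$-approximation.

The guarantees hold in expectation. The algorithms run in polynomial time, with an exponent that depends only on $\varepsilon$.

Theorems 1 and 2 settle the leading constant for unit weights, and show that it is twice the constant for set packing. Theorem 3 halves the weighted ratios for Problems 1–4. We do not determine the weighted constant: our results place it in $[\frac12,1]$.

### Ideas and credit

Taziki and Zenklusen [TZ] improve a set packing by *star swaps*. Such a swap removes one item, the head, and inserts many compatible items that conflict with it, so the head is paid for only once. They first process random weight buckets, and then sample stars at a low rate from a configuration LP.

Two difficulties arise in our problems. First, only out-neighborhoods are bounded, so one item may block arbitrarily many optimal items. Second, a knapsack constraint can be violated without any pairwise conflict.

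- **Section 3** handles the second difficulty. It extends the alteration method of [BKNS, BSSX] from independently sampled items to adaptively sampled stars.
- **Section 4** proves Theorem 3 by repeating the star swaps of [TZ] along a suitable layering. As in [HS, Ber], the gain comes from forcing a blocked item to have two blockers. We control marginals by simulation, as in [BSSX].
- **Section 5** proves Theorem 1. Its quadratic potential and its descent through neighborhoods are due to Hajiaghayi and Mittal [HM]. We adapt them to an average-degree hypothesis and randomize the descent so that Section 3 applies. Configurations of size independent of $k$ are also used in [HM, HMWZC].
- **Section 6** proves Theorem 2 from the PCP of Minzer and Zheng [MZ], with sparsification as in [LM]. The new ingredients are a ranking of the constraints and a one-sided consistency gadget. Together they charge almost every conflict to only one of its two items. Using affine maps as labels is borrowed from [HM], and our auxiliary gadget for equal ranks follows [LST].

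## 2. Oriented systems and the star LP

Throughout, $\eta\le 1/10$ is a small constant with $1/\eta$ an integer, and $k$ is sufficiently large in terms of $\eta$. The notation $O(\cdot)$ hides absolute constants.

Let $V$ be the set of $n$ items, with positive weights. Every singleton is feasible. We may assume $k<2n$, since otherwise a heaviest item is a $k/2$-approximation. Write $x(S)=\sum_{v\in S}x_v$ and $A_i(S)=\sum_{v\in S}A_{iv}$.

We equip $V$ with a loopless digraph in which **every feasible set contains at most $k$ members of each out-neighborhood $N^+(u)$**. Opposite arcs are allowed.

- In Problems 1 and 2, put $u\to v$ if some row $i$ has $A_{iu}>0$ and $A_{iv}>1/2$. A feasible set contains at most one such $v$ for each row of $u$.
- In Problem 3, put $u\to v$ if $v$ contains the left endpoint of an interval of $u$. Any two intersecting items are then joined by an arc.
- In Problems 4 and 5, use the given orientation.

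Let $N(v)$ be the neighborhood of $v$ in the underlying undirected graph, and let $N[P]=P\cup\bigcup_{v\in P}N(v)$. In Problems 3–5 the feasible sets are the independent sets of this graph. There we regard $A$ as having no rows.

Given an integer $s$ and a family $\mathcal H$ of subsets of $V$, the **star LP** has variables $x_v\in[0,1]$. It also has a variable $\lambda_{H,S}\ge0$ for each $H\in\mathcal H$ and each feasible $S\subseteq H$ with $1\le|S|\le s$. It maximizes $\sum_v w_vx_v$ subject to

$$
Ax\le\mathbf 1,\qquad x(N^+(v))\le k\quad(v\in V),
$$

and, for every $H\in\mathcal H$,

$$
\sum_{S\ni v}\lambda_{H,S}=x_v\quad(v\in H),\qquad
\sum_S\lambda_{H,S}\le1+\frac{x(H)}s. \tag{1}
$$

This is a relaxation: for a feasible set $O$, split each $O\cap H$ into $\lceil|O\cap H|/s\rceil$ parts of size at most $s$. We will take $s$ constant and $\mathcal H$ of polynomial size.

Fix an optimal solution $(x,\lambda)$, of value $W\ge\mathrm{OPT}$. Counting each edge at the tail of an arc gives, for every $U\subseteq V$,

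$$
\sum_{v\in U}x_v\,x(N(v)\cap U)
\le2\sum_{v\in U}x_v\,x(N^+(v)\cap U)
\le2k\,x(U). \tag{2}
$$

## 3. Repairing a union of random stars

Both algorithms generate a sequence of random feasible sets $Q_1,Q_2,\dots$ of bounded length. We call these sets *draws*. The law of a draw may depend on everything that happened before it.

Let $\mathbb E_j$ denote expectation conditional on the history before draw $j$, and let $q_j(v)=\mathbb E_j[\mathbf 1_{v\in Q_j}]$. The sequence is **$(C,\rho)$-spread** if the following always hold, for all items $v$, rows $i$ and draws $j$:

$$
\sum_jq_j(v)\le \frac{Cx_v}{k}, \tag{D1}
$$

$$
\mathbb E_j\big[\mathbf 1_{v\in Q_j}\,A_i(Q_j\setminus\{v\})\big]\le\rho\,q_j(v). \tag{D2}
$$

A set $I$ is **assembled** from the draws if it is partitioned into parts $I_j\subseteq Q_j$ with no edge between different parts.

**Lemma 4.** Let $C\ge1$, $\rho=\eta/(216C^2)$ and $k\ge C/\rho$. Given a set $I$ assembled from $(C,\rho)$-spread draws, together with its parts, one can efficiently find a feasible $I'\subseteq I$ with

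$$
\mathbb E\,w(I')\ge\mathbb E\,w(I)-\eta W/k.
$$

*Proof.* In Problems 3–5, $I$ is already feasible. Consider a packing program.

For $u\in I_j$, let $Z_i(u)$ be the sum of $A_{iv}A_{iv'}$ over unordered pairs of distinct items $v,v'\in I\setminus\{u\}$ that are not both in $I_j$. Set $Z_i(u)=0$ for $u\notin I$. Simultaneously delete every $u$ for which some row $i$ has $A_{iu}>0$ and $Z_i(u)\ge1/36$.

*Feasibility.* Suppose that $T$ is a minimal set of surviving items violating row $i$. All its entries in this row are positive. It meets at least two parts, because each part is feasible. An item of $T$ with entry above $1/2$ would be adjacent to all other items of $T$. Hence all entries are at most $1/2$, and $|T|\ge3$.

Let $u_0\in T$ have the smallest entry, so that $\sigma=A_i(T\setminus\{u_0\})>2/3$. The sum of $A_{iv}A_{iv'}$ over pairs in $T\setminus\{u_0\}$ is at least

$$
\tfrac12\sigma\left(\sigma-\tfrac12\right)>\tfrac1{18}.
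$$

If the pairs inside the part of $u_0$ contribute at least $1/36$, then every item of $T$ in another part was deleted. Otherwise $u_0$ was deleted. Both cases are contradictions.

*Expected loss.* We use a product bound. Suppose that $X^1_j,\dots,X^r_j\ge0$ are determined by the history through draw $j$, and that always $\sum_j\mathbb E_jX_j^h\le c_h$. Then

$$
\mathbb E\sum_{j_1,\dots,j_r\text{ distinct}}X^1_{j_1}\cdots X^r_{j_r}\le r!\,c_1\cdots c_r. \tag{3}
$$

To see this, fix one of the $r!$ orders of the indices. Given the history through the second-largest index, the sum over the largest index has conditional expectation at most the corresponding $c_h$. Now induct on $r$.

Fix $u$ and $i$, and let $p=C/k\le\rho$. Define

$$
B_j=\mathbf 1_{u\in Q_j},\qquad B'_j=B_j\,A_i(Q_j\setminus\{u\}),
$$

$$
L_j=A_i(Q_j),\qquad M_j=\sum_{v\in Q_j}A_{iv}\,A_i(Q_j\setminus\{v\}).
$$

By (D1), (D2) and $Ax\le\mathbf 1$, the sums of their conditional expectations are at most $px_u$, $\rho px_u$, $p$ and $\rho p$, respectively. With all sums over distinct indices,

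$$
Z_i(u)\le\tfrac12\sum B_jL_{j'}L_{j''}+\tfrac12\sum B_jM_{j'}+\sum B'_jL_{j'}.
$$

Thus (3) gives $\mathbb EZ_i(u)\le3p^3x_u+3\rho p^2x_u\le6\rho p^2x_u$. By Markov's inequality and a union bound over the rows of $u$, the item is deleted with probability at most $216k\rho p^2x_u=\eta x_u/k$. ∎

## 4. Arbitrary weights: proof of Theorem 3

### 4.1 Buckets and layers

Give each item $v$ the class $\lfloor\log_{\eta^{-2}}w_v\rfloor$. Choose a uniformly random residue modulo $1/\eta$, and delete the items whose class has this residue. A *bucket* consists of the items whose classes lie between two consecutive integers with this residue.

Weights within a bucket differ by a factor of at most $\Lambda=\eta^{-2/\eta}$. Weights in different buckets differ by a factor of at least $\eta^{-2}$.

Let $H_u$ be the set of neighbors of $u$ in its own bucket. Solve the star LP on the remaining items with $\mathcal H=\{H_u\}$ and with the constant $s$ given in Section 4.2. Over the choice of residue, $\mathbb EW\ge(1-\eta)\mathrm{OPT}$. From now on, fix the residue.

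Let $f_v$ be the total $x$-value of the neighbors of $v$ in heavier buckets. Put

$$
\Delta=2\Lambda/\eta,\qquad J=\lceil(2/\eta)\ln(\Lambda/\eta)\rceil.
$$

**Lemma 5.** One can efficiently find, in each bucket, sets $U_1\supseteq\dots\supseteq U_{J+1}$ whose *layers* $L_j=U_j\setminus U_{j+1}$ have two properties. First, the items outside all layers contribute at most $4\eta W$ to $\sum_v w_vx_v$. Second, each $v\in L_j$ satisfies

$$
x_v\ge\eta/n,\qquad x(H_v)\le\Delta k,\qquad
f_v+\tfrac12x(N(v)\cap U_j)\le(1+2\eta)k. \tag{4}
$$

*Proof.* We discard four groups, each contributing at most $\eta W$. Note that a subset of a bucket $B$ with $x$-value at most $(\eta/\Lambda)x(B)$ carries at most an $\eta$ fraction of the bucket's contribution.

(a) Discard the items with $x_v<\eta/n$. The loss is at most $\eta\max_vw_v\le\eta W$.

(b) Let $r_v$ be the $x$-value of the in-neighbors of $v$ in heavier buckets. The gap between buckets gives

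$$
\sum_vw_vx_vr_v\le\eta^2\sum_uw_ux_u\,x(N^+(u))\le\eta^2kW.
$$

Discard the items with $r_v>\eta k$.

(c) Discard the items with $x(H_v)>\Delta k$. By (2), their $x$-value in a bucket $B$ is at most $(\eta/\Lambda)x(B)$.

(d) Let $U_1$ be what remains of a bucket. For $U\subseteq U_1$, inequality (2) and step (b) give

$$
\sum_{v\in U}x_v\big(f_v+\tfrac12x(N(v)\cap U)\big)
\le\sum_{v\in U}x_v\big(r_v+x(N^+(v))\big)
\le(1+\eta)k\,x(U).
$$

Let $L_j$ consist of the items of $U_j$ that satisfy the last inequality in (4), and let $U_{j+1}=U_j\setminus L_j$. By Markov's inequality,

$$
x(U_{j+1})\le\frac{1+\eta}{1+2\eta}\,x(U_j)\le(1-\eta/2)\,x(U_j).
$$

Hence $x(U_{J+1})\le(\eta/\Lambda)x(U_1)$, and we discard $U_{J+1}$. ∎

### 4.2 Rounds of star swaps

Set

$$
z_v=(1-5\eta)\frac{x_v}k,\qquad
\gamma=\frac\eta2,\qquad
T=\frac8{\eta^2},\qquad
\beta=\frac\eta{JT},\qquad
C=\frac4\eta.
$$

Take $\rho$ from Lemma 4, and let $s=\lceil2\Delta/(\beta\rho)\rceil$ and $\kappa=\gamma(1-5\eta)/(\beta\rho k)$.

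Start with $I=\emptyset$ and process the buckets from heaviest to lightest. Within a bucket $B$, process the layers in the order $L_J,\dots,L_1$, spending $T$ rounds on each.

Each round has a set of *active* items in its layer. These sets are fixed before the process is run, and are specified below. An item of the layer is *available* if, at the start of the round,

- it is not in $I$,
- it has no neighbor in $I\setminus B$, and
- it has at most one neighbor in $I\cap B$.

A round makes the following independent random choices and then updates $I$.

1. Each active available item $v$ with no neighbor in $I$ makes a draw. It equals $\{v\}$ with probability $\gamma z_v$ and is otherwise empty.
2. Each $u\in I\cap B$ makes a draw. With probability $\beta$, it becomes a *head*. A head selects at most one configuration, choosing $S$ with probability $\kappa\lambda_{H_u,S}$. It keeps each active available member of $S$ independently with probability $\rho$, and the kept items form its draw. In all other cases its draw is empty.
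3. Remove the heads from $I$. Insert each drawn item that has no neighbor in another draw of this round.

Step 2 is well defined. By (1) and (4), its selection probabilities sum to at most $\kappa(1+\Delta k/s)\le1/(\beta\rho k)+1/2\le1$.

Condition on the state at the start of a round. An active available item $v$ can occur in only one draw: its own, or that of its unique neighbor in $I$. In either case it occurs with probability exactly $\gamma z_v$, because $\beta\kappa\rho x_v=\gamma z_v$.

Summing over the $T$ rounds of its layer gives (D1). The independent thinning of a feasible configuration gives (D2). Also, $I$ is always assembled from the draws. Indeed, the only possible old neighbor of an inserted item is its head, which is removed.

### 4.3 Marginals

Let $a_v$ be the unconditional probability that $v\in I$ at a given time. Call the choice of active sets *valid* if, in every round, an item $v$ of the current layer is

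- active whenever $a_v<z_v$ at the start of the round, and
- inactive whenever $a_v>(1+\gamma)z_v$ at the start of the round.

**Lemma 6.** For valid active sets, every item in a layer ends with $a_v\ge(1-\eta)z_v$.

*Proof.* A round increases $a_v$ by at most $\gamma z_v$, and only if $v$ is active. Hence $a_v\le(1+\eta)z_v$ for all items at all times.

Consider $v\in L_j$ at the start of a round of its layer. At this time $I\cap B\subseteq U_j$, and $I\setminus B$ lies in heavier buckets. By (4),

$$
\mathbb E\Big[|N(v)\cap(I\setminus B)|+\tfrac12|N(v)\cap I\cap B|\Big]
\le(1+\eta)(1-5\eta)(1+2\eta)\le1-2\eta.
$$

If $v$ is unavailable, then either the quantity in brackets is at least $1$, or $v\in I$. The latter has probability at most $1/k\le\eta$. So $v$ is available with probability at least $\eta$.

Given the state at the start of the round, the draws are independent. If $v$ is drawn, a neighbor therefore occurs in another draw with probability at most $\gamma z(N(v)\cap L_j)\le2\gamma\le1/2$, again by (4).

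Thus, whenever $a_v<z_v$, the round increases $a_v$ by at least

$$
\tfrac12\eta\gamma z_v-\beta z_v\ge\tfrac14\eta\gamma z_v=z_v/T.
$$

It follows that $a_v$ reaches $z_v$ during the $T$ rounds of its layer. Afterwards, $v$ can be removed only as a head in a round of its own bucket. So its final marginal is at least $(1-\beta)^{JT}z_v\ge(1-\eta)z_v$. ∎

We compute the active sets one round at a time. Once the earlier sets are fixed, simulate the earlier rounds repeatedly to estimate each relevant $a_v$ within $\gamma z_v/2$. Declare $v$ active if its estimate is below $(1+\gamma/2)z_v$.

Since $z_v\ge\eta/(2kn)$, Hoeffding's inequality shows that polynomially many simulations make all estimates accurate with probability at least $1-\eta$. In that event the active sets are valid.

Finally, run the process with fresh randomness and apply Lemma 4. By Lemmas 4–6, the expected output weight is at least $(1-O(\eta))\mathrm{OPT}/k$. Choosing $\eta$ small proves Theorem 3. ∎

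## 5. Unit weights: proof of Theorem 1

Here the role of the head is played by a whole region of the fractional solution. A large star drawn from the region shares the cost of deleting it.

Redefine the constants as

$$
J=\frac2\eta,\qquad
r_*=\frac3{\eta^2}\left(\frac4\eta\right)^J,\qquad
p_*=1+Jr_*,\qquad
C=\frac{16}{\eta^4}.
$$

Take $\rho$ from Lemma 4. Solve the star LP with

$$
\mathcal H=\{N[P]:|P|\le p_*\},\qquad s=\lceil48p_*/(\rho\eta^4)\rceil.
$$

Now $W=x(V)$. Let $U$ consist of the items with $x_v>0$ and $x(N(v))\le2k/\eta$. By (2), $x(U)\ge(1-\eta)W$.

### 5.1 The potential

Put $\ell=\eta k$. We maintain a shrinking set $U$ and a vector $y$ that is positive on $U$, zero elsewhere, and satisfies $y\le x/\ell$. Define

$$
g_v=y(N(v))+\ell\,\frac{y_v}{x_v},\qquad
\Phi=\sum_{v\in U}y_v(2-g_v).
$$

Initially $y_v=x_v/(2k+\ell)$ on $U$. By (2),

$$
\Phi_{\mathrm{init}}\ge\frac{x(U)}{2k+\ell}\ge\frac{(1-\eta)W}{(2+\eta)k}. \tag{5}
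$$

If $g_v<1-\eta$, we may *raise* $y_v$ by $\delta=\eta x_v/\ell$. This preserves $y\le x/\ell$ and increases $\Phi$ by $\delta(2-2g_v-\eta)>0$. Each item can be raised at most $1/\eta$ times in total.

To *delete* a set $H\subseteq U$ is to remove it from $U$ and set $y=0$ on it. The *cost* of the deletion is the decrease in $\Phi$. For nonempty $H$, define its average external degree by

$$
b(H)=\frac1{y(H)}\sum_{v\in H}y_v\,y(N(v)\setminus H).
$$

Expanding $\Phi$ shows that, when no item can be raised,

$$
\operatorname{cost}(H)
=\sum_{v\in H}y_v\big(2-g_v-y(N(v)\setminus H)\big)
\le y(H)\big(1+\eta-b(H)\big). \tag{6}
$$

### 5.2 The algorithm

Start with $I=\emptyset$ and perform phases until $U$ is empty. A phase first raises items for as long as possible. It then chooses any $v\in U$, sets $P=\{v\}$ and $H=N[P]\cap U$, and follows the first applicable case.

**Case A: $y(H)\le1/8$.** Make a draw that equals $\{v\}$ with probability $8y_v$ and is otherwise empty. In the first event, add $v$ to $I$ and delete $H$. In the second, delete only $v$.

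**Case B: $b(H)\ge1+\eta$.** Delete $H$.

**Case C: otherwise.** Repeat the following steps.

1. Let $b=b(H)$, $r=\lceil y(H)/\eta\rceil$, and $H^\circ=\{u\in H:y(N(u)\setminus H)\le b+\eta\}$.
2. Draw a feasible $Q\subseteq H^\circ$ of size $r$, using Lemma 7 below. Let $H'=H\cup(N[Q]\cap U)$.
3. If $b(H')\ge b-\eta$, add $Q$ to $I$, delete $H'$, and end the phase. Otherwise replace $H$ by $H'$ and $P$ by $P\cup Q$.

In Case C, each nonfinal iteration decreases the nonnegative number $b(H)$ by more than $\eta$. So there are at most $J$ iterations, and $b<1+\eta$ throughout.

Since $y(H)>1/8$, we have $r\le2y(H)/\eta$. Moreover,

$$
y(H')\le y(H)+r(b+\eta)\le r(b+2\eta)\le\frac4\eta\,y(H). \tag{7}
$$

At the start of the phase, $y(H)\le(2k/\eta+1)/\ell\le3/\eta^2$. Hence we always have $r\le r_*$, $|P|\le p_*$ and $H\subseteq N[P]$.

**Lemma 7.** Step 2 can be implemented so that (D2) holds and each $u\in H^\circ$ is drawn with probability at most $8x_u/(\eta^3k)$.

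*Proof.* Markov's inequality gives $y(H^\circ)\ge\eta y(H)/(b+\eta)\ge\eta y(H)/2$. Therefore

$$
x(H^\circ)\ge\ell\,y(H^\circ)\ge\eta^3kr/4.
$$

Write $\lambda_S=\lambda_{N[P],S}$. By (1), $\sum_S\lambda_S|S\cap H^\circ|=x(H^\circ)$. Call $S$ *rich* if $|S\cap H^\circ|\ge r/\rho$.

Since $P\subseteq U$, we have $x(N[P])\le3kp_*/\eta$. So, for large $k$, the configurations that are not rich contribute at most

$$
\frac r\rho\left(1+\frac{3kp_*}{\eta s}\right)\le\frac{\eta^3kr}8.
$$

The rich configurations therefore contribute some $Z\ge\eta^3kr/8$.

Choose a rich $S$ with probability $\lambda_S|S\cap H^\circ|/Z$, and let $Q$ be a uniformly random $r$-subset of $S\cap H^\circ$. Then $\Pr[u\in Q]\le rx_u/Z\le8x_u/(\eta^3k)$.

Given $S$ and $u\in Q$, any other member of $S$ is in $Q$ with probability at most $\rho$. Since $S$ is feasible, (D2) follows. ∎

### 5.3 Analysis

Every item that has positive probability in a draw is deleted by the end of that phase. A phase has at most $J$ draws, and in Case A we have $8y_v\le8x_v/(\eta k)$. So the draws are $(C,\rho)$-spread.

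Whenever a draw is added to $I$, its closed neighborhood is deleted from $U$. Hence $I$ is assembled from the draws.

We claim that the expected cost of each phase is at most $\theta=(1+4\eta)^2/4$ times the expected number of items it adds.

- In Case A, let $q=8y_v$ be the expected number added. By (6), the expected cost is at most $(1+\eta)(q/8+y_v)\le\theta q$.
- In Case B, the cost is at most zero by (6).
- In Case C, (6), (7) and the AM–GM inequality give

$$
\operatorname{cost}(H')\le r\,(b+2\eta)(1+2\eta-b)\le\theta r.
$$

Raising only increases $\Phi$, and the final potential is zero. Thus $\mathbb E|I|\ge\Phi_{\mathrm{init}}/\theta$. By (5) and Lemma 4, we obtain a feasible set of expected size at least

$$
\left(\frac{4(1-\eta)}{(1+4\eta)^2(2+\eta)}-\eta\right)\frac Wk
=(2-O(\eta))\frac Wk.
$$

There are at most $n$ phases, so the algorithm runs in polynomial time. This proves Theorem 1. ∎

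## 6. Hardness: proof of Theorem 2

A 2-CSP consists of variables with finite label sets and constraints on pairs of variables. Its *value* is the largest fraction of constraints satisfied by one labeling. We use the following result.

**Theorem (Minzer–Zheng [MZ, Theorem 1.3]).** For all $\eta,\tau>0$ and every sufficiently large power of two $R$, the following is NP-hard. Given a bipartite 2-CSP with at most $R$ labels per variable, distinguish value at least $1-\tau$ (YES) from value at most $R^{-(1-\eta)}$ (NO).

The notation in this section is independent of the previous sections. Set

$$
\tau=\eta/20,\qquad m=2/\eta,\qquad D=4(m+1)/\eta,\qquad T=D/\eta.
$$

Let $p$ be the largest prime with $(1+2\eta)Dp^m\le k$, and put $b=p^m$. By the prime number theorem, for large $k$,

$$
(1+2\eta)Db\le k\le(1+3\eta)Db. \tag{8}
$$

Choose a power of two $R\in[b^m,2b^m]$. For large $k$ we have $p\ge m/\eta$, $R\le b^{m+1}$ and $2Db\le b^2\le R^\eta$.

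### 6.1 A sparse CSP with ranks

Suppose that each constraint of a CSP has an integer *rank*. A *slot* is a pair $(y,c)$ such that variable $y$ occurs in a constraint of rank $c$. The constraints of the slot are the rank-$c$ constraints containing $y$.

**Lemma 8.** There is a randomized polynomial-time reduction from the problem above to a 2-CSP with at most $R$ labels per variable and ranks in $\{1,\dots,2T+D\}$, together with an integer $h$, such that:

- **(S1)** each slot has at most $b$ constraints;
- **(S2)** the two variables of a rank-$c$ constraint together have at most $D-1$ slots of rank greater than $c$.

In the YES case, with probability at least $0.9$, some labeling satisfies at least $(1-3\eta)Dbh$ constraints. In the NO case, with probability at least $0.9$, every labeling satisfies at most $(2+8\eta)h$ constraints.

*Proof.* Let the given instance have $n_0$ constraints, and put $h=Tn_0$. Replace each variable by as many *clones* as its degree, so each side has $n_0$ clones.

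The new variables are the pairs $(u,i)$ with $u$ a left clone and $i\in[T]$, and the pairs $(v,j)$ with $v$ a right clone and $j\in[T+D]$. There are $(2+\eta)h$ of them.

For every $(i,d)\in[T]\times[D]$, independently sample a batch of $M=\lfloor(1-\eta)bn_0\rfloor$ constraints. To sample one, choose a uniform original constraint and uniform clones $u,v$ of its two variables. Impose that constraint on $(u,i)$ and $(v,i+d)$, and give it rank $2i+d$. Each of $u$ and $v$ is uniformly distributed over the clones on its side.

Then delete all constraints of every slot that has more than $b$ constraints. This ensures (S1).

At a left variable $(u,i)$, the ranks have the form $2i+d'$ with $d'\in[D]$. At a right variable $(v,j)$, they have the form $2j-d'$. A constraint with offset $d$ thus has at most $D-d$ higher slots on the left and at most $d-1$ on the right. This proves (S2).

*YES case.* All constraints of a slot come from one batch. For a given sample and one of its slots, the number of other samples in that slot is binomial with mean at most $(1-\eta)b$. By Chebyshev's inequality, the sample is deleted with probability at most $2/(\eta^2b)$.

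Give every new variable the label of its original in an optimal labeling. The expected fraction of samples that are deleted or violated is at most $\tau+2/(\eta^2b)\le\eta/10$. So, with probability at least $0.9$, at least $(1-\eta)TDM\ge(1-3\eta)Dbh$ samples survive and are satisfied.

*NO case.* Fix a labeling of the new variables. For any batch, choosing one random clone of each original variable induces a random labeling of the original instance. Hence the samples are satisfied independently, each with probability at most $R^{-(1-\eta)}$.

Let $f=\lceil(2+8\eta)h\rceil$. There are at most $Dbh$ samples, so at least $f$ of them are satisfied with probability at most

$$
\left(\frac{eDbh}{f}\,R^{-(1-\eta)}\right)^f
\le R^{-(1-2\eta)f}\le R^{-(2+2\eta)h}.
$$

There are at most $R^{(2+\eta)h}$ labelings. A union bound gives failure probability at most $R^{-\eta h}\le0.1$. ∎

We now form the standard consistency graph $\Gamma$ [FGLSS]. Its items are the pairs $(e,\alpha)$, where $e$ is a constraint and $\alpha$ is a satisfying labeling of its two variables. An item inherits the rank of its constraint. Two items are adjacent if they give different labels to a common variable.

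The items of one constraint form a clique. The independence number of $\Gamma$ equals the maximum number of simultaneously satisfiable constraints. It remains to express independent set in $\Gamma$ as each of our five problems.

### 6.2 The graph problems

Order the items by increasing rank. By (S1) and (S2), the later neighbors of an item belong to at most $(D+1)b\le k$ constraints. They are therefore covered by $k$ cliques. So $\Gamma$ is inductively $k$-independent, and hence $k$-perfectly orientable.

For a $k$-interval representation, identify labels with integers in $[R]$. For each constraint $e$ and each variable $y$ of $e$, reserve a separate segment $\Sigma(e,y)$ of the line, with coordinates $[0,R+1]$.

For each variable $y$ of $e$, an item $(e,\alpha)$ with $a=\alpha(y)$ receives:

- the two long intervals $[0,a-\frac12]$ and $[a+\frac12,R+1]$ in $\Sigma(e,y)$;
- one short interval inside $(a-\frac12,a+\frac12)$ in $\Sigma(e',y)$, for every other constraint $e'$ at $y$ whose rank is at least that of $e$.

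Choose all short intervals pairwise disjoint. Items of the same constraint intersect. Items of different constraints intersect exactly when they disagree on a common variable. Each item has at most $(D+1)b+4\le k$ intervals, as required.

### 6.3 Demand matching and column-sparse packing

Let $n$ be the number of items. Give each item of rank $c$ the demand $n^c$. These numbers are polynomially bounded, since the ranks are bounded by a constant.

For each slot $(y,c)$ we create its own resources, all of capacity $n^c$. They are used only by items whose constraint contains $y$ and has rank at most $c$. Call such an item an *owner* of the slot if its rank is $c$, and a *visitor* if its rank is smaller.

An owner fills every resource it uses, whereas all visitors together fit. So a resource is overloaded exactly when it is used by an owner and at least one other item.

Identify labels with distinct affine maps $\mathbb F_p^m\to\mathbb F_p^m$. There are $b^{m+1}\ge R$ such maps. By (S1), we can give the constraints of the slot distinct *indices* $\xi\in\mathbb F_p^m$. An owner inherits the index of its constraint. Below, the label of an item means its label at $y$.

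**Point resources.** There is one resource $(\xi,g)$ for all $\xi,g\in\mathbb F_p^m$.

- A visitor with label $a'$ uses $(\xi,a'(\xi))$ for every $\xi$.
- An owner with index $\xi$ and label $a$ uses $(\xi,g)$ for every $g\ne a(\xi)$.

**Line resources.** There is one resource $(L,g)$ for every axis-parallel line $L\subseteq\mathbb F_p^m$ and every affine map $g:L\to\mathbb F_p^m$.

- A visitor with label $a'$ uses $(L,a'|_L)$ for every $L$.
- An owner with index $\xi$ and label $a$ uses every $(L,g)$ with $\xi\in L$, $g(\xi)=a(\xi)$ and $g\ne a|_L$.

**Peer resources.** Identify $\mathbb F_p^m$ with $\mathbb F_b$, and encode each label injectively as $(a_0,\dots,a_m)\in\mathbb F_b^{m+1}$. There is one resource $(j,t,g)$ for all $0\le j\le m$ and $t,g\in\mathbb F_b$.

- An owner with index $\xi$ and label $a$ uses $(j,t,\xi+ta_j)$ for all $j$ and $t$. Visitors use no peer resources.

**Lemma 9.** An owner and another item using the slot share one of its resources if and only if their labels differ.

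*Proof.* Consider first an owner with index $\xi$ and label $a$, and a visitor with label $a'$.

If $a=a'$, they share no resource by definition. If $a(\xi)\ne a'(\xi)$, they share the point resource $(\xi,a'(\xi))$. Otherwise $a$ and $a'$ are distinct affine maps that agree at $\xi$. They then differ on some axis-parallel line $L$ through $\xi$, and the two items share $(L,a'|_L)$.

Now consider two distinct owners, with indices $\xi,\xi'$ and labels $a,a'$. If $a_j\ne a'_j$ for some $j$, then $\xi+ta_j=\xi'+ta'_j$ has a solution $t$. So they share a peer resource.

Suppose that $a=a'$ and $\xi\ne\xi'$. They share no point or peer resource. A shared line resource $(L,g)$ would have $g$ agreeing with $a$ at two distinct points of $L$. This forces $g=a|_L$, which is excluded.

Finally, two distinct owners with $\xi=\xi'$ belong to the same constraint. We exempt such pairs from the statement: they always share a peer resource, at $t=0$, and they are always adjacent in $\Gamma$. ∎

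Suppose that two items disagree at a variable $y$. They overload a resource of the slot $(y,c)$, where $c$ is the larger of their ranks. Conversely, an independent set of $\Gamma$ contains at most one item per constraint, and its items agree on common variables. By Lemma 9, none of its owners shares a resource with another of its items. So the feasible sets are exactly the independent sets of $\Gamma$.

It remains to count the resources used by one item. There are $mb/p$ axis-parallel lines, so a visitor uses $b+mb/p$ resources of a slot. An owner uses $(m+1)(b-1)$ point and line resources and $(m+1)b$ peer resources.

An item owns two slots and, by (S2), visits at most $D-1$. Its total is therefore at most

$$
(D-1)\,b\left(1+\frac mp\right)+4(m+1)b\le(1+2\eta)Db\le k.
$$

We have obtained an instance of $k$-hypergraph demand matching, and hence of $k$-CS-PIP.

### 6.4 The gap

In all five problems, Lemma 8 and (8) give a ratio between the YES and NO bounds of

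$$
\frac{(1-3\eta)Db}{2+8\eta}\ge\left(\frac12-O(\eta)\right)k.
$$

Choose $\eta$ so that this exceeds $(\frac12-\frac\varepsilon2)k$. Polynomially many runs of a $(\frac12-\varepsilon)k$-approximation would then distinguish the two cases with bounded error. This proves Theorem 2. ∎
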